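\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bH}{\mathbf H}
\newcommand{\T}{\mathbb T}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\LARGE SPINON FOCK SPACE AND THE MASSIVE XXZ CHAIN}\\[12pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}
\noindent{\bf Abstract}
We prove that the description of the infinite antiferromagnetic XXZ chain postulated by Davies, Foda, Jimbo, Miwa and Nakayashiki is exact for every anisotropy $\Delta=-\cosh\gamma<-1$. The chain has precisely two pure ground states. Over each of them the spinon states are complete, the excitation spectrum is absolutely continuous, and the gap is $2\sinh\gamma\prod_{m\ge1}\tanh^2(m\gamma/2)$. The density matrix of a half chain has the spectrum predicted by Baxter's corner transfer matrix. The proof rests on expanding the spinon exchange algebra in modes. This gives a fermionic anticommutator together with positive descendant terms, so the modes are bounded operators.
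\end{quote}

\section{Introduction}

We apply the mode expansion of exchange algebras to the infinite spin chain
\[
H=\sum_{k\in\mathbb Z}h_k,\qquad
h_k=-\tfrac12\bigl(\sigma^1_k\sigma^1_{k+1}+\sigma^2_k\sigma^2_{k+1}+\Delta\sigma^3_k\sigma^3_{k+1}\bigr),\qquad \Delta=-\cosh\gamma,
\]
where $\gamma>0$. Put $x=e^{-\gamma}$ and $q=-x$. The sum defines a derivation $[H,\cdot\,]$ of the local observables and a dynamics $\alpha_t$ of their norm closure $\fA$. A \emph{ground state} is a state $\nu$ with $\nu(a^*[H,a])\ge0$ for all local $a$. The problem is to find all ground states and to diagonalise the Hamiltonian in their GNS representations.

An answer was proposed in \cite{DFJMN}, following \cite{Bax,FM}, and developed in the book \cite{JM}. One postulates that a half-infinite chain is a level 1 module $V(\Lambda_i)$ of $U_q(\widehat{sl}_2)$, and that states of the whole chain are maps between two such modules. The vacuum is taken to be $x^D$, where $D$ is the principal grading. Products of type II vertex operators, the spinons, are assumed to give a complete set of excitations. Their energies agree with the Bethe ansatz calculations of \cite{dCG,JKM}, and there is a spinon basis in the crystal limit $q=0$ \cite{NY}. To our knowledge the postulates themselves have remained unproved.

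The rigorous results known to us are as follows. The ground state energy per site is due to Yang and Yang \cite{YY}. The correlation functions of \cite{JMMN} were rederived from finite chains in \cite{KMT}, using a condensation property of Bethe roots which is proved in \cite{Koz}. Two N\'eel ordered ground states exist for every $\Delta<-1$ \cite{ADW}. For sufficiently large $|\Delta|$ there is a convergent expansion for a single interface \cite{DK}, and there are no non-periodic ground states \cite{Mat}. Completeness of Bethe states on the infinite line is known over the fully polarised state \cite{BG}, which is not a ground state here.

We prove the postulates for all $\Delta<-1$, and we prove that there are no further ground states. The method comes from Majid's treatment \cite{Maj} of the fermionic exchange algebra of a Baxterised Hecke R-matrix. He equates powers of the spectral parameters to obtain an anticommutator of two modes plus `descendants', and he moves a mode through a product by braided differentiation. The spinons obey an exchange relation of this kind, with an additional scalar factor. Our main observation is that, when this factor is kept, the descendants in one channel are positive operators. This bounds the modes, and braided differentiation then computes all scalar products.

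In Section 2 we use this to identify the Hilbert--Schmidt operators on the level 1 modules with the spinon Fock space. In Section 3 we show that the spin chain acts irreducibly on each sector of this space, and compute its spectrum. In Section 4 we classify the ground states, and Section 5 contains some remarks. Three further ideas are borrowed. The splitting of a field into Zamolodchikov--Faddeev creation and annihilation parts follows \cite{Miki,Sch,Lec}. The use of Cuntz isometries for states of a spin chain follows \cite{BJKW}. The smearing in time in Section 4 is taken from scattering theory, as in \cite{BDN}.

We now fix notation and state the algebraic results that we use. Let $(z)_\infty=\prod_{l\ge0}(1-x^{4l}z)$ and
\[
\varphi(z)=\frac{(x^6z)_\infty}{(x^4z)_\infty},\quad
\eta(z)=\frac{(z)_\infty}{(x^{-2}z)_\infty},\quad
\mu(z)=\frac{(q^3z)_\infty}{(qz)_\infty},\quad
g=\frac{(x^2)_\infty}{(x^4)_\infty},
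\]
\[
\tau(\xi)=\frac{\mu(\xi^{-2})}{\xi\,\mu(\xi^2)},\qquad
\kappa(\zeta)=\zeta\,\frac{(1-x^2\zeta^{-2})\varphi(\zeta^{-2})}{(1-x^2\zeta^2)\varphi(\zeta^2)}.
\]
Let $V=\mathbb C^2$ have orthonormal basis $v_\pm$. The R-matrix, in braid form, is
\[
R(\zeta)\,v_\eps\otimes v_\eps=\frac{v_\eps\otimes v_\eps}{\kappa(\zeta)},\qquad
R(\zeta)\,v_\eps\otimes v_{-\eps}=\frac{(1-x^2)\zeta\,v_\eps\otimes v_{-\eps}-x(1-\zeta^2)\,v_{-\eps}\otimes v_\eps}{\kappa(\zeta)(1-x^2\zeta^2)}.
\]
Up to a scalar and a diagonal gauge, this is the Baxterisation of the Hecke R-matrix of $sl_2$. It is a symmetric matrix, obeys the Yang--Baxter equation and $R(\zeta)R(1/\zeta)=R(1)=1$, and is unitary on the unit circle $\T$.

Let $e_i,f_i,t_i$ be the Chevalley generators and $|i\rangle$ the highest vector of $V(\Lambda_i)$, with $i$ taken modulo 2. We have $D|i\rangle=0$, $[D,f_j]=f_j$ and $\tr_{V(\Lambda_i)}y^D=\prod_{m\ge1}(1-y^{2m-1})^{-1}$. The vertex operators $\Phi_\eps(\zeta)$ and $\Psi_\eps(\xi)=\sum_m\psi_{\eps,m}\xi^m$ are formal series whose $m$th coefficients interchange the two modules and raise $D$ by $m$. They are uniquely determined by the relations
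\begin{equation}\label{inter}
\begin{aligned}
\Phi_-e_1&=e_1\Phi_-,&\Phi_+e_1&=e_1\Phi_++\zeta t_1\Phi_-,\\
\Phi_+f_1&=q^{-1}f_1\Phi_+,&\Phi_-f_1&=qf_1\Phi_-+\zeta^{-1}\Phi_+,\\
e_1\Psi_+&=q\Psi_+e_1,&e_1\Psi_-&=q^{-1}\Psi_-e_1+\xi\Psi_+,\\
f_1\Psi_-&=\Psi_-f_1,&f_1\Psi_+&=\Psi_+f_1+\xi^{-1}\Psi_-t_1^{-1},\\
t_1\Phi_\eps&=q^{-\eps}\Phi_\eps t_1,\qquad&t_1\Psi_\eps&=q^{\eps}\Psi_\eps t_1,
\end{aligned}
\end{equation}
the same relations for $e_0,f_0,t_0$ with the two components interchanged, and the normalisation
\[
\langle1|\Phi_-|0\rangle=\langle0|\Phi_+|1\rangle=g^{1/2},\qquad
\langle1|\Psi_+|0\rangle=\langle0|\Psi_-|1\rangle=g^{-1/2}.
\]
In the notation of \cite{JM} they are $g^{1/2}\Phi$ and $g^{-1/2}\Psi^*$. Counting weights gives
\begin{equation}\label{parity}
\Psi_\eps(-\xi)=(-1)^i\eps\,\Psi_\eps(\xi)\quad\text{on }V(\Lambda_i).
\end{equation}

The following facts about products of two vertex operators are theorems of representation theory \cite{FR,DFJMN,JM}. They do not depend on the postulates.

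\begin{itemize}
\item[(V1)] Let the left factor have argument $w_1$ and the right factor $w_2$, and put $z=w_2^2/w_1^2$. Every matrix element is a Laurent polynomial in $w_1,w_2$ times a \emph{pair factor}. This factor is $\varphi(z)$ for $\Phi\Phi$, $\eta(z)$ for $\Psi\Psi$, and $\mu(z)$ for $\Phi\Psi$ or $\Psi\Phi$.
\item[(V2)] As meromorphic functions, with tensor indices suppressed in the first line,
\[
\Phi(\zeta_1)\Phi(\zeta_2)=R(\zeta_2/\zeta_1)\Phi(\zeta_2)\Phi(\zeta_1),\qquad
\Psi(\xi_1)\Psi(\xi_2)=-R(\xi_1/\xi_2)\Psi(\xi_2)\Psi(\xi_1),
\]
\[
\Psi_{\eps'}(\xi)\Phi_\eps(\zeta)=\tau(\xi/\zeta)\Phi_\eps(\zeta)\Psi_{\eps'}(\xi).
\]
\item[(V3)] We have $\sum_\eps\Phi_{-\eps}(\zeta/x)\Phi_\eps(\zeta)=1$ and $\Phi_\eps(\zeta)\Phi_{-\eps'}(\zeta/x)=\delta_{\eps\eps'}$. The value of $(1-x^{-2}\xi_2^2/\xi_1^2)\Psi_\eps(\xi_1)\Psi_{-\eps'}(\xi_2)$ at $\xi_2=x\xi_1$ is $\delta_{\eps\eps'}$.
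\end{itemize}

Finally, $\tau$ is odd and $\tau(e^{i\theta})=e^{-ip(\theta)}$, where
\[
p'(\theta)=1+4\sum_{m\ge1}\frac{(-x)^m\cos2m\theta}{1+x^{2m}}=\frac{2K}{\pi}\operatorname{dn}\Bigl(\frac{2K\theta}{\pi}+K\Bigr)>0
\]
with elliptic nome $x$. Thus $\tau$ is a diffeomorphism of $\T$. We write
\begin{equation}\label{energy}
\cE(e^{i\theta})=\sinh\gamma\;p'(\theta),\qquad
\cE_\pm=\sinh\gamma\Bigl(\sum_{m\in\mathbb Z}(\pm x)^{m^2}\Bigr)^2,
\end{equation}
so that $\cE$ has range $[\cE_-,\cE_+]$. Integrals over circles use normalised Haar measure.

\section{Spinon Fock space}

We first make the modules into Hilbert spaces. Put $s_\eps(\zeta)=\Phi_{-\eps}(\zeta/x)$.

\begin{lemma}\label{hilbert}
The Hermitian form on $V(\Lambda_0)\oplus V(\Lambda_1)$ with $|0\rangle,|1\rangle$ orthonormal, $t_i^*=t_i$ and $f_i^*=qt_i^{-1}e_i$ is positive definite. Coefficient by coefficient,
\begin{equation}\label{adjoint}
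\Phi_\eps(\zeta)^*=\Phi_{-\eps}\bigl(1/(x\bar\zeta)\bigr),\qquad
\Psi_\eps(\xi)^*=\Psi_{-\eps}\bigl(1/(x\bar\xi)\bigr).
\end{equation}
On the completion $\cH=\cH^0\oplus\cH^1$ we have $\|s_\eps(\zeta)\|\le1$ for $x\le|\zeta|\le1$. For $|\zeta|=1$,
\begin{equation}\label{cuntz}
s_\eps(\zeta)^*s_{\eps'}(\zeta)=\delta_{\eps\eps'},\qquad \sum_\eps s_\eps(\zeta)s_\eps(\zeta)^*=1,\qquad s_\eps(\zeta)^*=s_{-\eps}(x\zeta).
\end{equation}
\end{lemma}

\begin{proof}
On each weight space the form is an even power of $q$ times Kashiwara's form, for which $f_i^*=q^{-1}t_ie_i$. The Gram matrix of the latter in the global basis is polynomial in $q$ and is the identity at $q=0$ \cite{Kas}. It is nonsingular for $-1<q<0$, since by \cite{FJ} the irreducible level 1 modules have the generic character at these values. By continuity it is positive definite.

Taking adjoints in (\ref{inter}) interchanges the $e$-relations and the $f$-relations, with $\eps$ replaced by $-\eps$ and the argument $w$ by $1/(x\bar w)$. The normalisation is preserved, so uniqueness gives (\ref{adjoint}).

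By (V1) the sum over intermediate degrees in $\Phi(\zeta_1)\Phi(\zeta_2)$ converges for $|\zeta_2/\zeta_1|<x^{-2}$. This covers both inversion relations in (V3). By (\ref{adjoint}) they say that, for $|\zeta|=1$, the $s_\eps(\zeta)$ extend to bounded operators satisfying (\ref{cuntz}). Hence $\|s_\eps(\zeta)\|\le1$ on both boundary circles. The maximum principle for matrix elements gives the bound between them.
\end{proof}

\begin{lemma}\label{products}
A matrix element of $\Psi(\xi_1)\cdots\Psi(\xi_n)$ or of $\Phi(\zeta')\Psi(\xi_1)\cdots\Psi(\xi_n)\Phi(\zeta'')$ is the product of all its pair factors, of $\prod_{k<l}(1-x^2\xi_l^2/\xi_k^2)^{-1}$, and of a Laurent polynomial.
\end{lemma}

\begin{proof}
From the definitions,
\begin{equation}\label{rational}
\varphi(z)\eta(z)=\frac{1-z}{(1-x^{-2}z)(1-x^2z)}.
\end{equation}
It follows that $(1-x^2z)R(\xi_1/\xi_2)\eta(1/z)/\eta(z)$ is a Laurent polynomial when $z=\xi_2^2/\xi_1^2$.

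Divide the matrix elements of every ordering of the product by their pair factors, as formal series in the ratios of successive arguments. By (V1) and (V2), an adjacent $\Phi$ and $\Psi$ can now be interchanged at the cost of a monomial. Two adjacent $\Psi$'s can be interchanged at the cost of a Laurent polynomial matrix, after multiplication by $1-x^2z$. In any ordering the powers of the rightmost variable are bounded below and those of the leftmost are bounded above. Moving $\Psi(\xi_k)$ to either end, we find that the divided series times $\prod_{k<l}(1-x^2\xi_l^2/\xi_k^2)$ involves finitely many monomials in the $\xi$'s.

This settles the first case. In the second, move both $\Phi$'s to the left. The coefficient of each monomial in the $\xi$'s is then a finite sum of monomials times matrix elements of $\varphi^{-1}\Phi\Phi$, and (V1) applies.
\end{proof}

From now on such products mean the meromorphic functions given by this lemma. The relations (V2) and (V3) hold inside them, as one sees by expanding in the remaining variables and continuing analytically.

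We next expand the exchange relation in modes. By (\ref{adjoint}), $\psi_{\eps,m}^*=x^m\psi_{-\eps,-m}$. Therefore
\[
M_m\equiv\sum_\eps\psi_{-\eps,-m}\psi_{\eps,m}=x^{-m}\sum_\eps\psi_{\eps,m}^*\psi_{\eps,m}\ge0.
\]
Let $\beta(\zeta)=(1+x\zeta)\varphi(\zeta^2)=\sum_{l\ge0}\beta_l\zeta^l$. The $q$-binomial theorem gives
\[
\varphi(z)=\sum_{l\ge0}(x^4z)^l\prod_{k=1}^l\frac{1-x^{4k-2}}{1-x^{4k}},
\]
so $\beta_0=1$ and all $\beta_l$ are positive.

\begin{propos}\label{modes}
On $V(\Lambda_0)\oplus V(\Lambda_1)$ we have
\begin{equation}\label{anticom}
\sum_\eps\{\psi_{-\eps,-m},\psi_{\eps,m}\}+\sum_{l\ge1}\beta_l(M_{m-l}+M_{-m-l})=g^{-1}(x^m+x^{-m}),
\end{equation}
the sum being finite on each vector. Hence $\|\psi_{\eps,m}\|^2\le g^{-1}(1+x^{2m})$. The von Neumann algebra generated by the modes is $B(\cH)$.
\end{propos}

\begin{proof}
Let $u$ be a homogeneous unit vector and put
\[
G(\zeta)=\sum_\eps\langle u,\Psi_{-\eps}(1)\Psi_\eps(\zeta)u\rangle=\sum_m\langle u,M_mu\rangle\zeta^m.
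\]
The eigenvalue of $R(\zeta)$ on $v_+\otimes v_-+v_-\otimes v_+$ is $\beta(\zeta)/\beta(1/\zeta)$. By (V2), $r=\beta G$ therefore satisfies $r(1/\zeta)=-r(\zeta)$. By (V1) and (\ref{rational}), $r$ is rational, and its poles in $\mathbb C^\times$ are simple and lie among $x,-x,1/x$. Antisymmetry excludes $-x$. Since $\beta(x)=1/g$, the residue in (V3) gives
\[
r(\zeta)=g^{-1}\Bigl(\frac1{1-\zeta/x}+\frac{x\zeta}{1-x\zeta}\Bigr)+\ell(\zeta),
\]
where $\ell$ is a Laurent polynomial with $\ell(1/\zeta)=-\ell(\zeta)$. Expand at $0$ and add the coefficients of $\zeta^m$ and $\zeta^{-m}$. Then $\ell$ drops out and we obtain the expectation of (\ref{anticom}) in $u$. This suffices, as all terms preserve the degree. The anticommutator term is $M_m+M_{-m}$, so positivity gives $M_m\le g^{-1}(x^m+x^{-m})$, which is the bound.

From (\ref{inter}), $f_1|1\rangle=g^{1/2}\psi_{-,1}|0\rangle$ and $f_0|0\rangle=g^{1/2}\psi_{+,1}|1\rangle$. Again by (\ref{inter}), the space generated from $|0\rangle,|1\rangle$ by the modes is then stable under $f_0,f_1$. So it is dense.

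Let $\mathcal N$ be the joint kernel of the $\psi_{\eps,m}$ with $m<0$. It is graded by $D$ and by $i$, and its homogeneous vectors remain in it under $e_0,e_1$. If it had a nonzero vector of positive degree, it would contain some $f_i|i\rangle$. But this vector lies in the range of some $\psi_{\eps,1}$, which is orthogonal to $\mathcal N$. Thus $\mathcal N$ is spanned by $|0\rangle,|1\rangle$. An operator commuting with all modes preserves $\mathcal N$. It is scalar there because the $\psi_{\pm,0}$ act irreducibly on $\mathcal N$. By density it is scalar on $\cH$.
\end{proof}

Let $\cS$ be the Hilbert space of Hilbert--Schmidt operators on $\cH$, and $\cS^{ij}$ the subspace of maps $\cH^j\to\cH^i$. Put
\[
Z=\tr_{\cH^j}x^{2D},\qquad \Omega_j=Z^{-1/2}x^D|_{\cH^j},\qquad
T(\zeta)X=\sum_\eps s_\eps(\zeta)Xs_{-\eps}(\zeta)\quad(x\le|\zeta|\le1).
\]
The operator $T(\zeta)$ is bounded on $\cS$, and by (\ref{cuntz}) it is unitary for $|\zeta|=1$. We write $T=T(1)$ and $s_\eps=s_\eps(1)$.

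The Fock space is defined as follows. Split $\fh=L^2(\T,V)$ into the two subspaces $\fh_i=\{f:f(-\xi)=(-1)^i\sigma^3f(\xi)\}$. The formula
\[
(\mathsf r_kF)(\xi_1,\dots,\xi_n)=-R_{k,k+1}(\xi_{k+1}/\xi_k)F(\dots,\xi_{k+1},\xi_k,\dots)
\]
defines a unitary action of the symmetric group. It preserves $\fh_{j+n-1}\otimes\cdots\otimes\fh_j$, because $R(-\zeta)=-(\sigma^3\otimes1)R(\zeta)(1\otimes\sigma^3)$ and $R$ commutes with $\sigma^3\otimes\sigma^3$. Let $\cF_n^j$ be the space of invariants in this tensor product, with $\cF_0^j=\mathbb C$, and let $P$ be the average over the group. For $F$ in the tensor product define
\[
W_n(F)=\int_{\T^n}\sum_{\eps_1,\dots,\eps_n}F_{\eps_1\cdots\eps_n}(\xi)\,\Psi_{\eps_1}(\xi_1)\cdots\Psi_{\eps_n}(\xi_n)\,\Omega_j.
\]
For the moment this is only an infinite matrix, with entries between homogeneous vectors. By Lemma~\ref{products} the product of vertex operators is regular on $\T^n$, so each entry is an $L^2$-continuous functional of $F$. By (V2), $W_n(F)=W_n(PF)$.

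\begin{lemma}\label{transfer}
Suppose that a finite sum $X=\sum_nW_n(F_n)$ belongs to $\cS$. Then, for $x\le|\zeta|\le1$,
\[
T(\zeta)X=\sum_nW_n\Bigl(\prod_{k=1}^n\tau(\xi_k/\zeta)\,F_n\Bigr),
\]
with $j$ replaced by $j+1$ on the right. In particular $T(\zeta)\Omega_j=\Omega_{j+1}$.
\end{lemma}

\begin{proof}
All the operators are bounded, so a matrix element of $T(\zeta)X$ is a convergent sum over the intermediate degrees on the two sides of $X$. We have $x^Ds_{-\eps}(\zeta)=\Phi_\eps(\zeta)x^D$. Hence the contribution of $F_n$ is the Laurent series in $\zeta',\zeta''$ of the matrix element of
\[
Z^{-1/2}\sum_\eps\int_{\T^n}F_n(\xi)\cdot\Phi_{-\eps}(\zeta')\Psi(\xi_1)\cdots\Psi(\xi_n)\Phi_\eps(\zeta'')x^D,
\]
evaluated at $\zeta'=\zeta/x$, $\zeta''=\zeta$. By Lemma~\ref{products} this series converges for $|\zeta'|\ge1\ge|\zeta''|>0$, since $\varphi$ and $\mu$ are regular on the closed unit disc. Now move $\Phi_\eps(\zeta)$ to the left by (V2) and apply (V3).
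\end{proof}

For a Laurent polynomial $f\in\fh_i$, let $\psi(f)=\int_\T\sum_\eps f_\eps(\xi)\Psi_\eps(\xi)$. This is a finite combination of modes, and by (\ref{parity}) it vanishes on $\cH^{i+1}$. Its adjoint is $\psi(f^\sharp)$, where $f^\sharp_\eps(\xi)=\overline{f_{-\eps}(\xi/x)}$ on $\T$. We write $\langle f|_k$ for the scalar product with $f$ in the $k$th tensor factor.

\begin{lemma}\label{wick}
For $F\in\cF_n^j$ and a Laurent polynomial $f\in\fh_{j+n}$,
\[
\psi(f)W_n(F)=W_{n+1}(f\otimes F)+nW_{n-1}(\langle f^\sharp|_1F).
\]
\end{lemma}

\begin{proof}
The left side is the integral of $f(\xi_0)\otimes F(\xi)$ against $\Psi(\xi_0)\cdots\Psi(\xi_n)\Omega_j$, with $\xi_0$ on a circle of radius greater than $1/x$. Shrinking this circle to $\T$ gives the first term on the right. By Lemma~\ref{products}, for almost every $\xi$ we cross only simple poles, at $\xi_0=\pm\xi_k/x$.

The integrand is even in $\xi_0$ by (\ref{parity}). It is symmetric in $\xi_1,\dots,\xi_n$ by (V2) and the invariance of $F$. So all $2n$ poles contribute equally. By (V3), the pole at $\xi_1/x$ contributes $\frac12W_{n-1}(\langle f^\sharp|_1F)$.
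\end{proof}

The second term is a braided derivative as in \cite{Maj}. Its coefficient $n$ is the value on invariant functions of the braided integer $1+\mathsf r_1+\mathsf r_1\mathsf r_2+\cdots$.

\begin{theorem}\label{fock}
The maps $(n!)^{-1/2}W_n$ give a unitary isomorphism
\[
\bigoplus_{n\ge0}\cF_n^j\longrightarrow\cS^{jj}\oplus\cS^{j+1,j}.
\]
Even $n$ corresponds to the first summand and odd $n$ to the second.
\end{theorem}

\begin{proof}
Let $\mathcal G_m$ consist of those elements of $\cS$ which are finite sums of $W_n(F_n)$ with $n>m$ and $F_n\in\cF^j_n$. Take $X\in\mathcal G_0$. By Lemma~\ref{transfer} and the Riemann--Lebesgue lemma in the coordinates $\tau(\xi_k)$, every matrix element of $T^{2r}X$ tends to zero as $r\to\infty$. The norm is constant, so $T^{2r}X\to0$ weakly. Since $T^2\Omega_j=\Omega_j$, it follows that $X\perp\Omega_j$.

The modes are bounded, so Lemma~\ref{wick} gives $\psi(f)\mathcal G_m\subset\mathcal G_{m-1}$ for $m\ge1$. Let $\mathcal P_m$ be the closed span of the products of at most $m$ modes with $\Omega_j$. Taking adjoints of the modes one at a time, we obtain $\mathcal G_m\perp\mathcal P_m$.

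We show by induction that $W_n$ maps $\cF_n^j$ into $\mathcal P_n$ and that $\|W_n(F)\|^2=n!\|F\|^2$. This is clear for $n=0$. Assume it up to $n$, and let $G=P(f\otimes F)$ and $G'=P(f'\otimes F')$ with $f,f',F,F'$ as in Lemma~\ref{wick}. That lemma shows that $W_{n+1}(G)$ and $W_{n+1}(G')$ lie in $\mathcal P_{n+1}$, and hence also in $\mathcal G_n$. It also gives
\[
\psi(f^\sharp)W_{n+1}(G')=W_{n+2}(f^\sharp\otimes G')+(n+1)W_n(\langle f|_1G').
\]
Two of these three terms are in $\cS$, so the remaining one is in $\mathcal G_{n+1}$. Using the orthogonality twice,
\begin{align*}
\langle W_{n+1}(G),W_{n+1}(G')\rangle&=\langle\psi(f)W_n(F),W_{n+1}(G')\rangle\\
&=(n+1)\langle W_n(F),W_n(\langle f|_1G')\rangle=(n+1)!\,\langle G,G'\rangle.
\end{align*}
Such $G$ span a dense subspace of $\cF_{n+1}^j$. The continuous extension is still given by $W_{n+1}$, because its matrix elements are continuous in $G$. This completes the induction. Different $n$ give orthogonal ranges, again by $\mathcal G_m\perp\mathcal P_m$.

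The closed sum of the ranges is stable under left multiplication by the modes, and hence by $B(\cH)$, by Proposition~\ref{modes}. It contains $\Omega_j$, so it contains $|u\rangle\langle v|$ for all $u\in\cH$ and all homogeneous $v\in\cH^j$. This proves surjectivity.
\end{proof}

We identify $\cS$ with $\bigoplus_n\cF_n$ from now on, where $\cF_n=\cF_n^0\oplus\cF_n^1$.

\section{Computation of the spin chain action}

For $\zeta_1,\dots,\zeta_N\in\T$, the relations (\ref{cuntz}) give a unitary map
\[
S(\zeta_1,\dots,\zeta_N):V^{\otimes N}\otimes\cH\to\cH,\qquad
v_{\eps_1}\otimes\cdots\otimes v_{\eps_N}\otimes u\mapsto s_{\eps_1}(\zeta_1)\cdots s_{\eps_N}(\zeta_N)u.
\]
An observable $a$ at the sites $1,\dots,N$ thus acts on $\cH$ by $\hat a=S(1,\dots,1)\,a\,S(1,\dots,1)^*$. Let $L(B)$ denote left multiplication on $\cS$. For $\zeta\in\T$ put $\lambda_\zeta(B)=\sum_\eps s_\eps(\zeta)Bs_\eps(\zeta)^*$, and let $\lambda=\lambda_1$. Then
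\begin{equation}\label{endo}
T(\zeta)L(B)T(\zeta)^{-1}=L(\lambda_\zeta(B)).
\end{equation}
For the matrix units at any site $k\in\mathbb Z$ we define
\[
\pi(E^{(k)}_{\eps\eps'})=T^{k-1}L(s_\eps s_{\eps'}^*)T^{1-k}.
\]
For $k\ge1$ this is left multiplication by $\lambda^{k-1}(s_\eps s_{\eps'}^*)=\hat E^{(k)}_{\eps\eps'}$. For $k\le0$, (\ref{cuntz}) shows that it is right multiplication by $\lambda^{-k}(s_{-\eps'}s_{-\eps}^*)$. Different sites therefore commute. So $\pi$ is a representation of $\fA$ in which $T$ implements translation by one site.

\begin{propos}\label{irred}
The operators $\hat a$ generate the von Neumann algebra $B(\cH^0)\oplus B(\cH^1)$. Hence the four spaces $\cS^{ij}$ carry inequivalent irreducible representations of $\fA$.
\end{propos}

\begin{proof}
The function $\tau$ is holomorphic and nonconstant on $1\le|\xi|\le1/x$. It has modulus one on both boundary circles, since $\tau(\xi/x)=1/\tau(\xi)$. Thus $|\tau|\le c<1$ on $|\xi|=x^{-1/2}$. By Lemma~\ref{transfer}, $T(x^{1/2})$ preserves each $\cF_n$ and has norm at most $c^n$ there.

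Suppose that $B$ commutes with every $\hat a$. Then for each $N$ we have $B=\lambda^N(B_N)$ with $\|B_N\|=\|B\|$. From $s_\eps^*=s_{-\eps}(x)$ and $y^Ds_\eps(\zeta)=s_\eps(y\zeta)y^D$ we get
\[
x^{D/2}Bx^{D/2}=T(x^{1/2})^N\bigl(x^{D/2}B_Nx^{D/2}\bigr).
\]
The vectors in brackets are bounded in $\cS$. Letting $N\to\infty$ and using Theorem~\ref{fock}, we find that the left side lies in $\cF_0$. So $B$ is scalar on each $\cH^i$. Conversely each $\hat a$ preserves $\cH^0$ and $\cH^1$. This proves the first assertion. The second follows because the two halves of the chain generate the left and the right multiplications by this algebra.
\end{proof}

Let $\bH$ be the self-adjoint operator which multiplies $\cF_n$ by $\cE(\xi_1)+\cdots+\cE(\xi_n)$.

\begin{propos}\label{dynamics}
For all $a\in\fA$ we have $e^{it\bH}\pi(a)e^{-it\bH}=\pi(\alpha_t(a))$.
\end{propos}

\begin{proof}
Differentiating the R-matrix gives
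\[
R_{k,k+1}(e^{-it})=1+\frac{it}{\sinh\gamma}(h_k+\text{const})+O(t^2).
\]
Let $a$ be supported in $1,\dots,N-2$, regarded as acting on $V^{\otimes N}$, and let $\zeta=e^{it}$. On the unit circle both sides of the first relation in (V2) are convergent series, so it holds between bounded operators. It gives
\[
S(\zeta,1,\dots,1)=S(1,\dots,1,\zeta)Q,\qquad Q=R_{N,N+1}(1/\zeta)\cdots R_{12}(1/\zeta).
\]
Hence $\lambda_\zeta(\hat a)$ is the conjugate of $Q(1\otimes a)Q^{-1}$ by $S(1,\dots,1,\zeta)$. Up to $O(t^2)$ in norm, $Q(1\otimes a)Q^{-1}$ is the translate by one site of $a+it[H,a]/\sinh\gamma$. This acts trivially on the last copy of $V$, so the last argument of $S$ does not affect its conjugate. Putting $U_t=T^{-1}T(e^{it})$ and using (\ref{endo}),
\begin{equation}\label{firstorder}
U_t\pi(a)U_t^{-1}=\pi(a)+\frac{it}{\sinh\gamma}\pi([H,a])+O(t^2).
\end{equation}

By Lemma~\ref{transfer}, $U_t$ multiplies $\cF_n$ by $\exp i\sum_k(p(\theta_k)-p(\theta_k-t))$, where $\xi_k=e^{i\theta_k}$. It commutes with $T$, so (\ref{firstorder}) holds for every local $a$. Its derivative at $t=0$ on $\cF_n$ is $i\bH/\sinh\gamma$.

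Let $Y$ have finitely many components. By (\ref{firstorder}), $U_t\pi(a)Y$ is differentiable in norm at $0$. Comparing components shows that $\pi(a)Y$ is in the domain of $\bH$ and that
\[
\bH\pi(a)Y=\pi(a)\bH Y+\pi([H,a])Y.
\]
These $Y$ form a core for $\bH$, and the local observables form a core for the generator of $\alpha_t$ \cite[Section 6.2]{BR}. The identity therefore extends to both domains. It follows that $e^{-it\bH}\pi(\alpha_t(a))e^{it\bH}$ has zero weak derivative on the domain of $\bH$ for local $a$, which gives the result.
\end{proof}

\begin{theorem}\label{spectrum}
For every $\Delta<-1$, the states $\omega_j(a)=\langle\Omega_j,\pi(a)\Omega_j\rangle$, $j=0,1$, are inequivalent pure ground states, interchanged by translation.
\begin{itemize}
\item[(a)] The GNS space of $\omega_j$ is $\cS^{jj}=\bigoplus_{n\ \mathrm{even}}\cF_n^j$, and the Hamiltonian acts there as multiplication by $\sum_k\cE(\xi_k)$. Its spectrum is
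\[
\{0\}\cup\bigcup_{m\ge1}[2m\cE_-,2m\cE_+].
\]
The eigenvalue $0$ is simple and the rest of the spectrum is purely absolutely continuous. The gap is
\[
2\cE_-=2\sinh\gamma\prod_{m\ge1}\Bigl(\frac{1-x^m}{1+x^m}\Bigr)^2.
\]
\item[(b)] The half chain $k\ge1$ acts irreducibly on $\cH^j$, and on this half chain
\begin{equation}\label{trace}
\omega_j(a)=Z^{-1}\tr_{\cH^j}(x^{2D}\hat a).
\end{equation}
Thus the reduced density matrix has eigenvalues $x^{2d}/Z$, $d\ge0$, with multiplicity the number of partitions of $d$ into odd parts.
\end{itemize}
\end{theorem}

\begin{proof}
Proposition~\ref{irred} identifies the GNS spaces and gives purity, inequivalence and (b). By Proposition~\ref{dynamics} and $\bH\Omega_j=0$, the GNS Hamiltonian is the restriction of $\bH$. It is nonnegative, so $\omega_j$ is a ground state.

An element of $\cF_n^j$ can be prescribed freely on a fundamental domain for the permutations and sign changes of the $\xi_k$. Hence the spectrum on $\cF_n^j$ is the whole interval $[n\cE_-,n\cE_+]$. For $n\ge1$ it is absolutely continuous, because $\sum_k\cE(\xi_k)$ is real analytic and nonconstant. The product for $\cE_-$ is Gauss's identity applied to (\ref{energy}).
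\end{proof}

\section{Classification of the ground states}

It remains to show that we have found all the ground states. We shall see that any ground state can be reproduced on a long interval by a state with boundedly many spinons on average. These disperse in time, and what they leave behind is a mixture of $\omega_0$ and $\omega_1$.

The functions $b_{\eps,l}=\sqrt{p'}\,\tau^lv_\eps$, $l\in\mathbb Z$, form an orthonormal basis of $\fh$, and each lies in $\fh_0$ or $\fh_1$. Define annihilation operators $z_{\eps,l}:\cF^j_n\to\cF^j_{n-1}$ by $z_{\eps,l}F=\sqrt n\,\langle b_{\eps,l}|_1F$.

We also need their mirror images. The antiunitary map $JX=X^*$ on $\cS$ interchanges left and right multiplication, so conjugation by $J$ preserves the set of local observables. By (\ref{adjoint}), it acts on wave functions by conjugating, flipping the spins and reversing the order of the tensor factors. Thus $z'_{\eps,l}=Jz_{\eps,l}J$ acts by $\sqrt n\,\langle b_{-\eps,-l}|_n$.

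\begin{lemma}\label{local}
The operators $z_{\eps,l}$ and $z'_{\eps,l}$ are bounded. For local $a$, the norms of their commutators with $\pi(a)$ decrease faster than any power of $l$ as $l\to+\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{wick}, $L(\psi_{\eps,0})$ is the sum of the creation operator of the constant function $v_\eps$ and an annihilation operator. Choose $\chi\in C_c^\infty(0,\infty)$ with $\chi(E)=(E/\sinh\gamma)^{1/2}$ on $[\cE_-,\cE_+]$, and write $\chi(E)=\int\hat\chi(t)e^{itE}dt$. The annihilation operator lowers the energy, so it drops out on smearing. This gives
\[
z_{\eps,l}^*=T^l\Bigl(\int\hat\chi(t)\,e^{it\bH}L(\psi_{\eps,0})e^{-it\bH}dt\Bigr)T^{-l},
\]
which is bounded by Proposition~\ref{modes}.

Now $L(\psi_{\eps,0})$ commutes with the half chain $k\le0$. Let $a_{-l}$ be the translate of $a$ by $-l$. By the Lieb--Robinson bound \cite[Section 6.2]{BR}, the distance of $\alpha_t(a_{-l})$ from the algebra of that half chain is at most $Ce^{v|t|-l}$, for constants $C,v$. Apply Proposition~\ref{dynamics} and split the integral at $|t|=l/(2v)$. Since $\hat\chi$ is a Schwartz function, the estimate follows. Conjugating by $J$ gives it for $z'_{\eps,l}$.
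\end{proof}

Let $\mathcal K$ be an auxiliary Hilbert space. Call a bounded sequence $Y_r\in\cF_n\otimes\mathcal K$ \emph{dispersed} if $C_kY_r\to0$ for every compact operator $C$ on $\fh$ and every $k\le n$. Here $C_k$ acts on the $k$th factor of $\fh^{\otimes n}$. For $n=0$ there is no condition.

\begin{lemma}\label{dispersed}
Let $a$ be local, with $\omega_0(a)=\omega_1(a)=0$. If $Y_r\in\cF_n\otimes\mathcal K$ and $Y'_r\in\cF_m\otimes\mathcal K$ are dispersed, then $\langle Y'_r,\pi(a)Y_r\rangle\to0$.
\end{lemma}

\begin{proof}
We use induction on $n+m$, for all $\mathcal K$ and $a$ at once. The case $n=m=0$ is the hypothesis on $a$. Otherwise we may assume $n\ge1$, passing to $a^*$ if necessary.

Let $\Pi$ be the projection of $\fh$ onto the span of the $b_{\eps,l}$ with $l\ge0$. It is the Hardy projection in the coordinate $\tau$, so its commutator with any continuous function is compact. Let $M$ be a continuous matrix function on $\T^n$. Approximating it uniformly by sums of products of functions of one variable, we get $[\Pi_k,M]Y_r\to0$.

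Each permutation acts by permuting the variables and multiplying by such an $M$. Choosing one that carries the first variable to the last gives $P\Pi_1Y_r-P\Pi_nY_r\to0$. Hence
\[
Y_r-P\Pi_1Y_r-P(1-\Pi_n)Y_r\to0.
\]
We may omit finitely many basis vectors from $\Pi$ and from $1-\Pi$ here. Fix $l_0\ge1$, and let $A$ and $A'$ be the column operators with entries $z_{\eps,l}$ and $z'_{\eps,l}$, $l\ge l_0$. Then
\[
nY_r-A^*AY_r-A'^*A'Y_r\to0.
\]

The operators $A,A':\cF_n\to\cF_{n-1}\otimes\ell^2$ have norm at most $\sqrt n$. Each acts on a single tensor factor, so it takes dispersed sequences to dispersed sequences. By induction $\langle AY'_r,\pi(a)AY_r\rangle\to0$, and likewise for $A'$. (These terms are zero if $m=0$.) Therefore
\[
\limsup_r|\langle Y'_r,\pi(a)Y_r\rangle|\le C\sum_{\eps,\ l\ge l_0}\bigl(\|[z_{\eps,l},\pi(a^*)]\|+\|[z'_{\eps,l},\pi(a^*)]\|\bigr),
\]
with $C$ independent of $l_0$. Let $l_0\to\infty$ and use Lemma~\ref{local}.
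\end{proof}

\begin{theorem}\label{unique}
For every $\Delta<-1$, the ground states of the infinite XXZ chain are exactly the convex combinations of $\omega_0$ and $\omega_1$.
\end{theorem}

\begin{proof}
Let $\nu$ be a ground state, $I$ a finite interval, and $H_I$ the sum of the bonds inside $I$. For any state $\nu'$ there are finitely many observables $c_s$ in $I$ with $\sum_sc_s^*bc_s=\nu'(b)1$ for all $b$ supported in $I$. Only two bonds cross the boundary, so
\[
\Bigl\|\sum_sc_s^*[H,c_s]-\nu'(H_I)+H_I\Bigr\|\le4\|h_0\|.
\]
Taking $\nu'=\omega_0$ and applying the ground state $\nu$ gives $\nu(H_I)\le\omega_0(H_I)+4\|h_0\|$. Now take $\nu'=\nu$ and form the unit vector $Y_I=(\pi(c_s)\Omega_0)_s\in\cS\otimes\ell^2$. It reproduces $\nu$ on $I$, and
\[
\langle Y_I,\bH Y_I\rangle=\sum_s\omega_0(c_s^*[H,c_s])\le8\|h_0\|.
\]
Its mean number of spinons is therefore at most $n_0=8\|h_0\|/\cE_-$, independently of $I$.

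Let $a$ be local with $\omega_0(a)=\omega_1(a)=0$, and put $Y_I(t)=e^{-it\bH}Y_I$. Ground states are invariant under $\alpha_t$ \cite[Section 5.3]{BR}. For each integer $r\ge1$ the set of $\alpha_t(a)$ with $0\le t\le r$ is norm compact. So we can choose $I=I_r$ so large that
\begin{equation}\label{approx}
|\langle Y_I(t),\pi(a)Y_I(t)\rangle-\nu(a)|\le1/r\qquad(0\le t\le r).
\end{equation}

Fix an injective positive compact operator $C$ on $\fh$. Multiplication by $\cE$ has no eigenvalues, so the RAGE theorem \cite{RS} gives
\[
\delta_r\equiv\Bigl\|\frac1r\int_0^re^{it\cE}C^2e^{-it\cE}dt\Bigr\|\to0.
\]
The average over $0\le t\le r$ of $\sum_n\sum_{k\le n}\|C_kY_{I_r}(t)_n\|^2$ is at most $n_0\delta_r$. Choose $t_r\in[0,r]$ at which this sum is at most $n_0\delta_r$, and put $Y_r=Y_{I_r}(t_r)$. Every compact operator is a norm limit of operators $BC$ with $B$ bounded. Hence, for each $n$, the $n$-spinon components of the $Y_r$ form a dispersed sequence.

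The part of $Y_r$ with more than $n$ spinons has squared norm at most $n_0/n$, uniformly in $r$. Lemma~\ref{dispersed} therefore gives $\langle Y_r,\pi(a)Y_r\rangle\to0$, and (\ref{approx}) gives $\nu(a)=0$. Thus $\nu$ is a linear combination of $\omega_0$ and $\omega_1$ on local observables, and so on $\fA$. These are inequivalent pure states, so the combination is convex. The converse is immediate from Theorem~\ref{spectrum}.
\end{proof}

\section{Concluding remarks}

Every limit of ground states of finite chains is a ground state, whatever the boundary conditions. By Theorem~\ref{unique}, translation invariant ground states of periodic chains therefore converge to $\frac12(\omega_0+\omega_1)$. The traces (\ref{trace}) were evaluated in \cite{JMMN}, and the resulting integrals are now identified as the correlation functions of the two pure ground states. They include Baxter's staggered magnetisation $\prod_{m\ge1}\tanh^2(m\gamma)$. Theorem~\ref{spectrum}(b) proves the entanglement spectrum proposed in \cite{PKL}, and Theorem~\ref{fock} supplies the resolution of the identity assumed in the form factor expansions of \cite{JM}.

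Our argument needs $x<1$ and says nothing about the massless regime or the isotropic point. It is natural to ask about the chains associated with other R-matrices, such as those of $sl_n$ or of higher spin. One would need a replacement for the positivity in (\ref{anticom}), and we have not established one in those cases.

\end{document}
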